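\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\BB{\mathbf{B}}
\def\PP{\mathbf{P}}
\def\ee{\mathbf{e}}
\def\bpi{\boldsymbol{\pi}}
\def\A{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\NN{\mathcal{N}}
\def\C{\mathbb{C}}
\def\Pj{\mathbb{P}}
\def\CAT{\mathrm{CAT}}
\def\Re{\operatorname{Re}}
\def\ad{\operatorname{ad}}
\def\k{\kappa}
\def\eps{\varepsilon}

\title[A negatively curved structure for complex braid groups]
{A negatively curved structure\\ for complex braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an action of the braid group of any irreducible complex reflection group on a complete $\CAT(-1)$ space, with compact quotient. This action is used to prove the conjecture that the curve graph of such a group, that is, its graph of irreducible parabolic subgroups, is Gromov hyperbolic. We also show that the graph is unbounded, and obtain a Nielsen--Thurston dichotomy for complex braids.
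\end{abstract}
\maketitle

\section{Introduction}

Brou\'e, Malle and Rouquier~\cite{bmr} attach a braid group to every finite complex reflection group. The symmetric group gives the ordinary braid group, which is at once a Garside group and the mapping class group of a punctured disc. It is natural to ask how much of these two theories survives for the other reflection groups.

The Garside side is well developed: see Bessis--Corran~\cite{bc} and Corran--Picantin~\cite{cp} for the series~$(e,e,n)$, and Bessis~\cite{bessis} for the general picture. The other side rests on the theorem of Masur and Minsky~\cite{mm} that the curve graph of a surface is hyperbolic. In general there is no surface, but there is still a curve graph. Our purpose is to prove that it is always hyperbolic.

\subsection{The braid groups and their parabolic subgroups}\label{ss:groups}

Throughout, $W\subset U(V)$ is a finite irreducible reflection group of rank $n=\dim_\C V$. We write $\A$ for its set of reflecting hyperplanes, $X$ for their complement, and
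\[\PP=\pi_1(X),\qquad \BB=\pi_1(X/W).\]
The loop $\theta\mapsto e^{i\theta}x$ defines an element $\bpi\in\PP$ which is central in~$\BB$.

The stabilizer $W_x$ of a point $x\in V$ is again a reflection group. Braids supported near $x$ form a copy of its braid group in~$\BB$. The conjugates of these copies are the \emph{parabolic subgroups} of~$\BB$, and their intersections with $\PP$ are the \emph{pure parabolic subgroups}. Such a subgroup is \emph{proper} if $x\ne0$. It is \emph{irreducible} if $W_x$ is non-trivial and irreducible on the orthogonal of its fixed space.

Let $\BB_0$ be a parabolic subgroup with image $W_x$. Forgetting the hyperplanes which miss $x$ defines a map from $\PP$ to the pure braid group of $W_x$, and this map is an isomorphism on $\BB_0\cap\PP$. We call it the \emph{retraction}. It shows that two nested parabolic subgroups with the same image in $W$ are equal.

\subsection{The curve graph}

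The centre of an irreducible parabolic subgroup is infinite cyclic~\cite{bessis,dmm}. The \emph{curve graph} $\CC(W)$ has as vertices the proper irreducible parabolic subgroups, two of them being adjacent when their centres commute. It was introduced by Cumplido, Gebhardt, Gonz\'alez-Meneses and Wiest~\cite{cggw} for real groups, and by Gonz\'alez-Meneses and Marin~\cite{gm} in general. These authors, and Garnier~\cite{garnier} for the group $G_{31}$, prove:
\begin{equation}\label{inter}
\text{an intersection of two parabolic subgroups is parabolic.}
\end{equation}

The element $\bpi$ of a proper irreducible parabolic subgroup $\BB_0$ will be called its \emph{twist}. It winds once around each hyperplane of $W_x$ and zero times around the others. By~\eqref{inter}, $\BB_0$ is therefore the smallest parabolic subgroup containing its twist. So an element which commutes with the twist normalizes $\BB_0$ and centralizes its centre. Hence we may, and will, regard $\CC(W)$ as \emph{the commuting graph of the twists}.

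The hyperbolicity of $\CC(W)$ was raised in~\cite{cggw} for Artin groups of spherical type, and is conjectured for all $W$ in~\cite{gm}. In type~$A$ it is the Masur--Minsky theorem, and Calvez and Cisneros de la Cruz~\cite{cc} deduced type~$B$ from it. Calvez and Wiest~\cite{cw} built another hyperbolic graph from any Garside structure, and Antol\'in and Cumplido~\cite{ac} used that graph to study parabolic subgroups of Artin groups. We know of no earlier proof of the conjecture for the series $D_n$ or $(e,e,n)$, nor for the types $E_6,E_7,E_8$. We will show:

\begin{theorem}\label{main}
For every irreducible complex reflection group $W$ of rank at least three, the curve graph $\CC(W)$ is connected, Gromov hyperbolic, and of infinite diameter.
\end{theorem}

\begin{theorem}\label{nt}
In rank at least three, every element of $\BB$ either acts loxodromically on $\CC(W)$, or has a non-trivial power which normalizes a proper irreducible parabolic subgroup.
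\end{theorem}

\subsection{Garside structures \emph{vs} Dunkl metrics}

Both results come from a geometric model for $\BB$.

\begin{theorem}\label{space}
In rank at least two, $\BB$ acts by isometries on a complete $\CAT(-1)$ space $Y$, with compact quotient. The stabilizer in $\PP$ of any point is the product of $\langle\bpi\rangle$ and a proper, possibly trivial, pure parabolic subgroup.
\end{theorem}

The model is not built from a monoid. Extending Thurston's work in type~$A$~\cite{thurston}, Couwenberg, Heckman and Looijenga~\cite{chl} put an incomplete complex hyperbolic metric on $\Pj(X)$. We take for $Y$ the completion of its universal cover.

The difficulty lies at the added points, where one must prove that certain infinitely branched flat cones are $\CAT(0)$. Questions of this kind go back to Charney--Davis~\cite{cd} and Allcock~\cite{allcock}, and the two-dimensional case was treated by Panov~\cite{panov}. We deform the links of these cones, without ever increasing a length, until they collapse. The deformation is Moser's flow, and its monotonicity is a new inequality (Proposition~\ref{ineq}). It is then exploited through Bowditch's idea of shrinking short loops~\cite{bowditch}. Our arguments do not use the classification of reflection groups, although some of the quoted results do.

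\bigbreak

The paper is laid out as follows. Section~\ref{s:def} constructs the deformation (Theorem~\ref{contract}). Section~\ref{s:geom} deduces the curvature bounds (Theorems~\ref{cones} and~\ref{space}). Section~\ref{s:graph} passes from $Y$ to the curve graph (Theorems~\ref{main} and~\ref{nt}).

\section{A contracting deformation}\label{s:def}

We begin this section by recalling the Dunkl metrics and stating the deformation theorem. We then describe the metrics near the hyperplanes, and establish the inequality on which the theorem depends. The deformation itself is built last.

\subsection{Background on Dunkl metrics}

For $H\in\A$, let $\alpha_H$ be a linear form with kernel $H$, and $\Pi_H$ the orthogonal projection onto $H^\perp$. Write $\alpha=\prod_H\alpha_H$. Let $h_0$ be the Hermitian form of $V$ and $E$ the Euler vector field. Hermitian forms are linear in the first variable. By Schur's lemma, $\sum_H\Pi_H$ is the scalar $c=|\A|/n$. For a real parameter $\k$, put
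\[\Omega_x(v)=\sum_{H\in\A}\frac{\alpha_H(v)}{\alpha_H(x)}\,\Pi_H,\qquad \nabla=d-\k\Omega,\qquad p=1-\k c.\]
The \emph{Dunkl connection} $\nabla$ on the tangent bundle of $X$ is flat and torsion-free, and we have
\[\Omega(v)w=\Omega(w)v,\qquad \Omega(E)=c,\qquad \nabla E=p\cdot\mathrm{id}.\]

\begin{theorem}[{\cite[Section~3]{chl}}]\label{chl}
Let $n\ge2$. There are $\eps_0>0$ and a smooth family of $W$-invariant $\nabla$-parallel Hermitian forms $h=h_\k$ on $X$, for $0<\k<1/c+\eps_0$, such that:
\begin{itemize}
\item for $\k<1/c$, the form $h$ is positive definite;
\item for $\k=1/c$, it is positive semidefinite with kernel $\C E$;
\item for $\k>1/c$, it has signature $(n-1,1)$ and $h(E,E)<0$.
\end{itemize}
\end{theorem}

For $n=1$ we have $c=1$, and we take $h=|y|^{-2\k}|dy|^2$ with $0<\k<1$. In all cases $h_{\lambda x}=|\lambda|^{-2\k c}h_x$ on constant vectors, where the subscript now indicates the base point.

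When $p\ne0$, the field $\ee=E/p$ satisfies $\nabla\ee=\mathrm{id}$. It is thus the position vector in suitable flat local coordinates. For $p>0$, put $r^2=h(\ee,\ee)$. Then $(X,h)$ is the Riemannian cone over the level set $\{r=1\}$. We denote by $K_\k(W)$ the metric completion of the universal cover of $(X,h)$. It is the Euclidean cone over $S_\k(W)$, the completion of the universal cover of $X\cap\{r=1\}$.

We will show in Subsection~\ref{ss:flow}:

\begin{theorem}\label{contract}
Let $n\ge2$. For $0<\k\le\k'<1/c$ there are homeomorphisms $\Psi_{\k,\k'}:S_\k(W)\to S_{\k'}(W)$, compatible with composition, such that:
\begin{itemize}
\item[$(a)$] $\Psi_{\k,\k'}$ is $1$-Lipschitz, and its inverse is $p(\k)/p(\k')$-Lipschitz;
\item[$(b)$] the Lipschitz constant of $\Psi_{\k,\k'}$ tends to $0$ as $\k'\to1/c$.
\end{itemize}
\end{theorem}

\subsection{Charts}

Let $x\ne0$. Write $V=L\oplus V_1\oplus\dots\oplus V_k$, where $L$ is the fixed space of $W_x=W_1\times\dots\times W_k$ and $W_i$ is irreducible on $V_i$. Objects attached to $W_i$ carry the index $i$.

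We have $c_i<c$. Indeed, $c_i=c$ would force $\Pi_H$ to vanish on $V_i$ whenever $x\notin H$, and $V_i$ would be $W$-stable. In particular $c>1$ for $n\ge2$. We shrink $\eps_0$ so that $\k c_i<1$ always holds.

The following local product structure is essentially known~\cite{chl,dbp}. We include a proof because we need its dependence on $\k$.

\begin{lemma}\label{chart}
Let $I$ be a compact interval of parameters. On a neighbourhood of $x$ there are $W_x$-equivariant holomorphic coordinates $\Phi_\k=(\ell,y_1,\dots,y_k)$, centred at $x$, in which $\nabla$ is the product of the trivial connection on $L$ and the Dunkl connections of the $W_i$. In these coordinates,
\[h=h_L\oplus\lambda_1h_1\oplus\dots\oplus\lambda_kh_k,\qquad E=E_L+\sum_i\frac p{p_i}E_i.\]
Here $h_L$ is a constant Hermitian form on $L$, the $\lambda_i$ are positive constants, and $E_L$ is an affine vector field on $L$. All these data are smooth in $\k\in I$.
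\end{lemma}

\begin{proof}
Take $x$ as the origin of a linear coordinate $z$, with Euler field $E_0$. Write $\Omega=\Omega_0+\Omega'$, where $\Omega_0$ collects the hyperplanes through $x$ and $\Omega'$ is holomorphic. The operator $N=\Omega_0(E_0)$ is $0$ on $L$ and $c_i$ on $V_i$. So the eigenvalues of $\k N$ and of $\k\ad N$ lie in $(-1,1)$. It follows that the equations
\[\nabla_{E_0}A=0,\quad A(0)=1-\k N,\qquad\nabla_{E_0}\xi=Az,\quad\xi(0)=0\]
have unique power series solutions, an endomorphism $A$ and a vector field $\xi=z+O(|z|^2)$. On each line through the origin the equations are regular singular, so the solutions converge. They are holomorphic in $\k$, and $W_x$-invariant by uniqueness.

The form $\beta=\nabla A$ is $\nabla$-closed and vanishes on $E_0$. Suppose it is non-zero, and let $\beta_m$ be its lowest homogeneous component, $dz$ having degree one. Cartan's formula gives $(m-\k\ad N)\beta_m=0$, whence $m=0$. But $\beta_0=-\k[\Omega_0,1-\k N]=0$. Thus $\nabla A=0$. The form $\nabla\xi-A$ is then closed, vanishes on $E_0$, and has components of degree at least one. The same argument shows $\nabla\xi=A$.

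Hence $\nabla\nabla\xi=0$, and the flow of $\xi$ preserves $\nabla$. By Poincar\'e's linearization theorem there is a unique $\Phi_\k$, tangent to the identity, which carries $\xi$ to $E_0$. It is holomorphic in $\k$ and equivariant, so it preserves the hyperplanes. In the new coordinates $\nabla$ is invariant under dilations. It is therefore equal to its scaling limit $d-\k\Omega_0$.

The loop $y_i\mapsto e^{i\theta}y_i$ has holonomy $e^{2\pi i\k c_i}\ne1$ on $V_i$, and trivial holonomy on the other factors. So the factors are $h$-orthogonal, and a single-valued parallel section of $V_i$ is zero. Applying this to the $V_i$-component of $E-(p/p_i)E_i$ gives the formula for $E$.

It remains to see that a parallel Hermitian form for $W_i$ is a real multiple of $h_i$. This is clear in rank one. So the lemma holds at \emph{subregular} points, those lying on exactly one hyperplane $H$. Near such a point, locally uniformly in $\k<1/c$, we obtain
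\begin{equation}\label{subreg}
h\asymp h_0+|\alpha_H|^{-2\k}|d\alpha_H|^2.
\end{equation}
In higher rank, another parallel form for $W_i$ differs from $h_i$ by a parallel endomorphism. By~\eqref{subreg}, its entries are $O(|\alpha_H|^{-\k})$, so it extends holomorphically to $V_i$. It is homogeneous of degree zero, hence constant. It commutes with all the $\Pi_H$ of $W_i$, hence is scalar.

Finally, $\lambda_i>0$ holds for $\k\le1/c$ by Theorem~\ref{chl}, since $E=E_L$ for $\k=1/c$. It persists for $\k>1/c$ because $h$ is non-degenerate there.
\end{proof}

For $p>0$, translate the coordinate $\ell$ so that $E_L/p$ is the position vector of $L$. Then $r^2=h_L(\ell,\ell)+\sum\lambda_ir_i^2$. By induction on the rank, $r$ extends continuously to $V$, jointly in $\k$, and is positive outside the origin.

Local fundamental groups inject into $\PP$, by the retraction. So near any point over $x$, the cone $K_\k(W)$ is isometric to an open subset of
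\begin{equation}\label{model}
L\times K_\k(W_1)\times\dots\times K_\k(W_k),
\end{equation}
compatibly with $r$. Finitely many charts cover the compact set $\{r=1\}$.

We will twice use the extension theorems for plurisubharmonic functions~\cite{gr} in the following form.
\begin{itemize}
\item[$(\ast)$] Let $U\subset V$ be open. A plurisubharmonic function on $U\cap X$ which is bounded above near each subregular point of $U$ is locally bounded above on $U$.
\end{itemize}

\subsection{A convexity inequality}

Define the symmetric bilinear form
\[Q(v,w)=\tfrac1c\,h(\Omega(v)w,E),\]
and write $Q(v)=Q(v,v)$. Observe that $Q(v,E)=h(v,E)$.

\begin{proposition}\label{ineq}
For $0<\k<1/c$, every tangent vector of $X$ satisfies $|Q(v)|\le h(v,v)$.
\end{proposition}

There is equality in rank one, so let $n\ge2$. By density, we may consider a vector $v\in X$ at a point $x\in X$ such that the line $y(\tau)=x+\tau v$ meets the hyperplanes at distinct points $\tau_H\in\C$. Put
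\[w(\tau)=h_{y(\tau)}(v,v),\qquad R(\tau)=r(y(\tau))^2.\]
From $\nabla_v\ee=v$ and $\nabla_vv=-\k\Omega(v)v$ we find
\begin{equation}\label{R}
\partial\bar\partial R=w,\qquad\partial^2R=-\frac{1-p}p\,Q(v).
\end{equation}
Near $\tau_H$, the function $w$ is the sum of a smooth function and a smooth multiple of $|\tau-\tau_H|^{-2\k}$. The same holds for $R$, with exponent $2-2\k$. Near infinity, $w$ and $R$ are smooth functions of $1/\tau$ multiplied by $|\tau|^{2p-2}$ and $|\tau|^{2p}$ respectively.

\begin{lemma}\label{hodge}
For every $a\in\C$ distinct from the $\tau_H$, we have
\[\lim_{\eps\to0}\int_{|\tau-a|>\eps}\frac{w(a)-w(\tau)}{|\tau-a|^{2+2p}}\,d^2\tau\ \ge\ 0.\]
\end{lemma}

\begin{proof}
We may assume $a=0$. On $\C$ minus $0$ and the $\tau_H$, give the trivial bundle with fibre $V$ the metric $k=|\tau|^{-2p}h_{y(\tau)}$. Its Chern connection $D=\nabla-p\,d\tau/\tau$ is flat.

There is no non-zero square-integrable holomorphic form $s\,d\tau$. Indeed, $k$ is bounded below near the finite punctures, so $s$ would be entire. At infinity $k\asymp|\tau|^{-2}h_0$, which forces $s=0$.

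For square-integrable $1$-forms, put $q(\psi)=\|\psi^{1,0}\|^2-\|\psi^{0,1}\|^2$. We claim that $q(\psi)\le0$ if $\psi$ is closed. Write $\psi=\psi_0+\psi_1$, where $\psi_1$ is the orthogonal projection on the closure of $\{Dg: g\in C_c^\infty\}$. By Stokes' formula, $\psi_1$ is $q$-orthogonal to all closed forms, so $q(\psi)=q(\psi_0)$. Now $\psi_0$ is closed and coclosed, so its $(1,0)$-part is holomorphic, hence zero. This proves the claim.

The form $\omega=v\,d\tau/\tau$ is closed, and square-integrable away from $0$. Since $p$ is not an integer, there is a holomorphic $g$ near $0$ with $Dg=\omega$ and $g(0)=-v/p$. Let $\chi$ be a cut-off function equal to $1$ near $0$, and put $\psi=\omega-D(\chi g)$. For small $\eps$, Stokes' formula gives
\begin{align*}
q(\psi)&=\int_{|\tau|>\eps}\frac{w(\tau)}{|\tau|^{2+2p}}\,d^2\tau+\frac14\oint_{|\tau|=\eps}\frac{\partial\,k(g,g)}{\partial|\tau|}\,ds\\
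&=\int_{|\tau|>\eps}\frac{w(\tau)}{|\tau|^{2+2p}}\,d^2\tau-\frac\pi p\,w(0)\,\eps^{-2p}+O(\eps^{2-2p}).
\end{align*}
Since $\int_{|\tau|>\eps}|\tau|^{-2-2p}d^2\tau=\pi\eps^{-2p}/p$, the limit in the statement is $-q(\psi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ineq}]
Up to a positive constant, the limit in Lemma~\ref{hodge} is the fractional Laplacian $(-\partial\bar\partial)^pw$ at $a$. The function $w$ lies locally in $W^{s,1}$ for all $s<2-2\k$, and $2p<2-2\k$ because $c>1$. So the distribution $(-\partial\bar\partial)^pw$ has no singular part at the $\tau_H$, and is non-negative.

By the Riesz decomposition theorem~\cite[Chapter~I]{landkof}, a non-negative function with this property is a constant plus the Riesz potential of a positive measure. The constant is zero because $w$ tends to $0$. Thus, for some measure $\mu\ge0$,
\[w(\tau)=\int|\tau-a|^{2p-2}\,d\mu(a).\]
Consider
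\[F(\tau)=\frac1{p^2}\int\partial^2|\tau-a|^{2p}\,d\mu(a).\]
It satisfies $|F|\le\frac{1-p}p\,w$, and $\bar\partial F=\partial w=\bar\partial(\partial^2R)$ as distributions. So $F-\partial^2R$ is entire. It tends to $0$ at infinity, hence vanishes. The result follows from~\eqref{R}.
\end{proof}

The inequality becomes much stronger at the end of the parameter interval.

\begin{lemma}\label{small}
As $\k$ increases to $1/c$, we have $|Q(v)|\le Cp\,h(v,v)$ for all $v$ orthogonal to $E$, where $C$ is independent of the point of $X$.
\end{lemma}

\begin{proof}
By homogeneity and compactness, it suffices to work in one chart of Lemma~\ref{chart}, with $1/c\in I$. Let $|\cdot|'$ be the norm of the flat positive form $h'=h_0|_L\oplus h_1\oplus\dots\oplus h_k$. The linear form $h_L(\cdot,E_L)$ is smooth in $\k$ and vanishes for $p=0$. Hence
\begin{equation}\label{Op}
|h(v,E)|\le Cp\,|v|'.
\end{equation}

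Write $\k\Omega=\k\Omega_0+\Gamma$, where $\Omega_0$ is the sum of the forms $\Omega_i$ in the coordinates $\Phi_\k$. The tensor $\Gamma$ is the difference of two trivial connections, so it is holomorphic and $W_x$-equivariant. By equivariance, $\Gamma(v,v')$ is tangent to a hyperplane $H$ along $H$ whenever $v$ and $v'$ are. With~\eqref{subreg} for the $W_i$, this shows that $\|\Gamma\|'$ is bounded near subregular points. As $h'$ is flat, $\sup_\k\log\|\Gamma\|'$ is plurisubharmonic. By $(\ast)$, $\|\Gamma\|'$ is bounded. Using~\eqref{Op} for $\Gamma$ and Proposition~\ref{ineq} for the $W_i$, we obtain
\begin{equation}\label{Qp}
|Q(v)|\le Cp\,|v|'^2.
\end{equation}

Next, $\partial\big(h(E,E)/p\big)=h(\cdot,E)$ vanishes for $p=0$. So $h(E,E)/p$ tends to a constant $A\ge0$, uniformly in the chart. Suppose $A=0$. Then $r^2=h(E,E)/p^2$ has a limit, which is locally bounded and homogeneous of degree zero, and whose complex Hessian is $h_{1/c}$. A bounded plurisubharmonic function on $\Pj(X)$ extends to $\Pj(V)$ and is constant, whereas $h_{1/c}\ne0$. Thus $A>0$.

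Choose a complement $L'$ to $E_L(0)$ in $L$ for $\k=1/c$. For small $p$ and near $x$, the space $L'\oplus\bigoplus V_i$ is a complement to $E$, on which $h$ and $h'$ are uniformly comparable. If $v$ lies in this space, its component $v^\perp$ orthogonal to $E$ satisfies
\[Q(v^\perp)=Q(v)-\frac{h(v,E)^2}{h(E,E)},\qquad h(v^\perp,v^\perp)=h(v,v)-\frac{|h(v,E)|^2}{h(E,E)}.\]
The lemma now follows from~\eqref{Op}, \eqref{Qp} and $A>0$.
\end{proof}

\subsection{The flow}\label{ss:flow}

In this subsection $n\ge2$ and $0<\k<1/c$, and $|\cdot|$ is the norm of $h$. Define a self-adjoint endomorphism $u$ by $\partial_\k h=h(u\,\cdot,\cdot)$. Differentiating $h^{-1}\partial h=-\k\Omega$ in $\k$ gives, in a real direction $v$,
\begin{equation}\label{du}
\nabla_vu=-\Omega(v)-\Omega(v)^*.
\end{equation}
We consider the following vector field on $X$, with $\k$ as time:
\[Z=-\frac12\,u\,\ee-\frac cp\,\ee.\]

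\subsubsection{First variation}

\begin{lemma}\label{var}
The flow of $Z$ preserves $r$. A tangent vector $v$ carried by the flow satisfies
\[\frac d{d\k}|v|^2=h(uv,v)+2\Re h(\nabla_vZ,v)=-\frac cp\big(|v|^2-\Re Q(v)\big).\]
Moreover $\|\nabla Z\|\le\frac12\|u\|+2c/p$.
\end{lemma}

\begin{proof}
We have $\partial_\k r^2=h(u\ee,\ee)+(2c/p)r^2=-2\Re h(Z,\ee)$, so $r$ is preserved. By~\eqref{du} and $\Omega(v)\ee=cv/p$,
\[\nabla_vZ=-\frac12uv-\frac c{2p}v+\frac12\Omega(v)^*\ee.\]
Since $h(w,\Omega(v)^*\ee)=(c/p)Q(v,w)$, the second assertion follows. A symmetric complex bilinear form has the same norm as its quadratic form, so Proposition~\ref{ineq} gives the third.
\end{proof}

\subsubsection{Completeness}

\begin{lemma}\label{log}
For $\k$ in a compact interval and $x$ in a bounded subset of $X$, we have $\|u\|\le C\big(1+\big|\log|\alpha(x)|\big|\big)$.
\end{lemma}

\begin{proof}
By~\eqref{du}, $h(u\xi,\xi)$ is pluriharmonic for every local parallel field $\xi$. So $\sup_\k\|u\|+\log|\alpha|^2$ is plurisubharmonic on $X$. Near a subregular point, $h$ is the pull-back of $h_L\oplus\lambda|y|^{-2\k}|dy|^2$ by $\Phi_\k$, and $\partial_\k\Phi_\k$ is tangent to the hyperplane. Differentiating gives $\|u\|\le C-\log|y|^2$. Now apply $(\ast)$.
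\end{proof}

\begin{lemma}\label{complete}
Every trajectory of $Z$ is defined for all $\k\in(0,1/c)$.
\end{lemma}

\begin{proof}
Let $x(\k)$ be a trajectory, with $\k$ in a relatively compact interval. Since $r$ is preserved, it stays in a compact subset of $V\setminus\{0\}$. Let $\delta(\k)$ be the $h_\k$-distance from $x(\k)$ to the union of the hyperplanes. By the charts, $\delta$ tends to $0$ if $x(\k)$ approaches a hyperplane. So it suffices to bound $\delta$ below. As $\delta$ is lower semicontinuous, it is enough to prove, for $\eps$ of either sign,
\begin{equation}\label{dini}
\delta(\k+\eps)\le\big(1+c|\eps|/p\big)\,\delta(\k)+o(\eps).
\end{equation}

Fix $\k$. The distance $\delta$ is realized by a unit speed geodesic $\sigma:(0,\delta]\to X$ which ends at $x(\k)$, and tends to a point of a hyperplane as $t\to0$. Use the chart at that point, or the identity if it is the origin. By minimality,
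\[\sigma(t)=(0,t^{1/p_1}y_1,\dots,t^{1/p_k}y_k)\qquad\text{for small }t.\]
Consider the circle through $\sigma(t)$ obtained by rotating the coordinate $y_i$. Its length is $O(t)$, and on it $\|\nabla Z\|=O(|\log t|)$ by Lemmas~\ref{var} and~\ref{log}. Its holonomy on $V_i$ is a scalar different from $1$. Since $Z$ is single-valued, its $V_i$-component is $O(t|\log t|)$. Hence $h(Z,\sigma')\to0$ as $t\to0$.

Now deform $\sigma$ near $t=\delta$ so that it ends at $x(\k+\eps)$, and measure it with $h_{\k+\eps}$. Lemma~\ref{log} allows differentiation under the integral. The derivative of the length at $\eps=0$ is
\[\int_0^\delta\tfrac12h(u\sigma',\sigma')\,dt+\Re h(Z,\sigma')\big|_{t=\delta}
=\int_0^\delta\Big(\tfrac12h(u\sigma',\sigma')+\Re h(\nabla_{\sigma'}Z,\sigma')\Big)dt.\]
By Lemma~\ref{var} and Proposition~\ref{ineq}, its absolute value is at most $c\delta/p$. This proves~\eqref{dini}.
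\end{proof}

\subsubsection{Proof of Theorem~\ref{contract}}

By Lemmas~\ref{var} and~\ref{complete}, the flow gives diffeomorphisms between the sets $X\cap\{r=1\}$ for different values of $\k$. By Proposition~\ref{ineq},
\[\frac{d\log p}{d\k}=-\frac cp\ \le\ \frac d{d\k}\log|v|\ \le\ 0.\]
Lifting to the universal covers and extending to the completions, we obtain the maps $\Psi_{\k,\k'}$ and~$(a)$.

A vector tangent to $\{r=1\}$ can be written $v=ia\,\ee+v^\perp$, with $a$ real and $v^\perp$ orthogonal to $E$. Then $Q(v)=Q(v^\perp)-a^2$. By Lemma~\ref{small}, $\Re Q(v)\le|v|^2/2$ for $\k$ near $1/c$. Hence $\frac d{d\k}\log|v|\le-c/(4p)$. The integral of $c/p$ diverges at $1/c$, which gives~$(b)$.\qed

\section{A new geometric structure}\label{s:geom}

The aim of this section is to prove Theorem~\ref{space}. After some metric preliminaries, we treat the flat cones, and then pass to the complex hyperbolic metric.

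\subsection{Background on short paths}

We use~\cite{bh} for the standard facts on curvature bounds. In particular, a Euclidean cone is $\CAT(0)$ if and only if its base is $\CAT(1)$. The next lemma is a form of Bowditch's criterion~\cite{bowditch} which does not need local compactness. Homotopies of paths fix the endpoints.

\begin{lemma}\label{straight}
Let $S$ be a complete length space in which all balls of some fixed radius are $\CAT(1)$. One can attach to each path $\beta$ of length less than $\pi$ a local geodesic $\sigma(\beta)$ so that:
\begin{itemize}
\item[$(a)$] $\beta$ is homotopic to $\sigma(\beta)$ through paths no longer than $\beta$, and $\sigma(\beta)=\beta$ if $\beta$ is a local geodesic;
\item[$(b)$] $\sigma$ is constant along any homotopy through paths of length less than $\pi$.
\end{itemize}
If local geodesics of length less than $\pi$ are determined by their endpoints, then $S$ is $\CAT(1)$.
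\end{lemma}

\begin{proof}
We use patchwork along a curve~\cite[Chapter~9]{akp}: a local geodesic of length less than $\pi$ is the image of a geodesic of some $\CAT(1)$ space, under a local isometry defined near that geodesic. Give the set of these local geodesics the uniform metric. The endpoint map from it to $S\times S$ is then a local homeomorphism. Under its local inverse, the length changes by at most the total displacement of the endpoints. On geodesics of length at most $\ell<\pi$, this inverse is Lipschitz with a constant depending only on $\ell$.

Uniform limits of local geodesics of bounded length are local geodesics. So the path $t\mapsto(\beta(0),\beta(t))$ lifts to a family $\gamma_t$ starting at the constant geodesic, and $\gamma_t$ is no longer than $\beta|_{[0,t]}$. Put $\sigma(\beta)=\gamma_1$. Replacing $\beta|_{[0,t]}$ by $\gamma_t$ gives $(a)$. The monodromy principle for local homeomorphisms gives $(b)$.

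Under the last hypothesis, points at distance less than $\pi$ are joined by a unique geodesic, which varies continuously with them. Alexandrov's patchwork~\cite[II.4.9]{bh} then applies.
\end{proof}

\subsection{The cones are $\CAT(0)$}

\begin{theorem}\label{cones}
For $0<\k<1/c$, the cone $K_\k(W)$ is $\CAT(0)$.
\end{theorem}

\begin{proof}
We use induction on the rank. In rank one, $S_\k(W)$ is a line.

Let $n\ge2$. For every $\k<1/c$, the models~\eqref{model} are $\CAT(0)$ cones by induction. So $S_\k(W)$ satisfies the hypothesis of Lemma~\ref{straight}. It is simply connected: any loop is homotopic to a nearby loop in the dense regular part, which is a universal cover. By Theorem~\ref{contract}, we may regard the $S_\k(W)$ as one space carrying a decreasing family of metrics $d_\k$.

Fix $\k_1$. Let $\beta$ and $\beta'$ be local geodesics for $d_{\k_1}$ with the same endpoints, both of length at most $\ell<\pi$. Their lengths remain at most $\ell$ for all $\k\ge\k_1$. Let $J$ be the set of $\k\in[\k_1,1/c)$ for which $\sigma(\beta)=\sigma(\beta')$ holds in the metric $d_\k$.

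If $\k\in J$, then $\beta$ and $\beta'$ are homotopic through paths of $d_\k$-length at most $\ell$. By Theorem~\ref{contract}$(a)$, these paths have $d_{\k'}$-length less than $\pi$ whenever $\ell\,p(\k')/p(\k)<\pi$. Every such $\k'\ge\k_1$ lies in $J$, by Lemma~\ref{straight}$(b)$. So $J$ is open and closed.

By simple connectivity, $\beta$ and $\beta'$ are homotopic. Using broken geodesics, we may choose a homotopy through paths of bounded $d_{\k_1}$-length. By Theorem~\ref{contract}$(b)$, these paths are all shorter than $\pi$ when $\k$ is close to $1/c$. So $J$ is not empty.

Thus $\k_1\in J$, that is, $\beta=\beta'$. By Lemma~\ref{straight}, $S_{\k_1}(W)$ is $\CAT(1)$.
\end{proof}

\subsection{The space $Y$ is $\CAT(-1)$}

Let $n\ge2$, and fix $\k\in(1/c,1/c+\eps_0)$. Represent a tangent vector of $\Pj(X)$ by a vector $v$ orthogonal to $E$, and give it the squared norm $h(v,v)/|h(\ee,\ee)|$. This metric is $W$-invariant, and locally isometric to complex hyperbolic space with curvatures in $[-4,-1]$. Let $(Y,d)$ be the completion of the universal cover of $\Pj(X)$. The group $\BB$ acts on $Y$, and $\bpi$ acts trivially.

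Consider the chart at a point $x\ne0$. Split $L$ orthogonally as the negative line spanned by $E_L(0)$ and a positive subspace $L'$, and put
\[K=L'\times K_\k(W_1)\times\dots\times K_\k(W_k).\]
Since $\k c_i<1$, this is a complete $\CAT(0)$ cone by Theorem~\ref{cones}. Write $r(y)$ for the distance to its vertex, and
\[\langle y,y'\rangle=\tfrac12\big(r(y)^2+r(y')^2-d_K(y,y')^2\big).\]
Let $e^{i\theta}$, for real $\theta$, be the flow on $\C\times K$ which is multiplication by $e^{i\theta}$ in flat coordinates.

The local fundamental group at $[x]$ injects into $\PP/\langle\bpi\rangle$, since $\bpi$ winds around a hyperplane missing $x$. So, for some $\eps\le1/8$, a neighbourhood of any point of $Y$ over $[x]$ consists of the orbits under $e^{i\theta}$ of the points
\[z=(a,y)\in\C\times K,\qquad|a|^2=1+r(y)^2,\qquad r(y)<\eps.\]
Here we keep track of a real determination of $\arg a$, and $h=-|da|^2+h_K$. Define
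\begin{align*}
b(z,z')&=\Re(a\bar a')-\langle y,y'\rangle,\\
D(z,z')&=\max\big\{b(z,e^{i\theta}z'):\ |\arg a-\arg a'-\theta|\le1\big\}.
\end{align*}
The function $D$ depends only on the orbits. Since $|\langle y,y'\rangle|\le1/64$, the maximum is attained where $|\arg a-\arg a'-\theta|\le1/3$. We have $D\ge1$, with equality exactly for equal orbits.

The function $-\langle\cdot,y'\rangle$ is $r(y')$ times a Busemann function of $K$. Hence $b(\cdot,z')$ is convex and positively homogeneous on $\C\times K$.

\begin{lemma}\label{local}
On the ball $r(y)\le\eps/4$ we have $\cosh d=D$, and this ball is $\CAT(-1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\cosh d\ge D$.} Fix $z'$, and extend $D(\cdot,z')$ homogeneously. Let $z$ be a regular point where this locally Lipschitz function is differentiable. Rotate $z'$ so that $D(z,z')=b(z,z')$. The convex function $b(\cdot,z')$ touches $D(\cdot,z')$ from below at $z$, so the two have the same differential there.

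In flat coordinates $b=-\Re h$, and this differential is $b(\cdot,G)$ with $G=(a',g)$ and $|g|\le r(y')$. Thus $b(G,G)\ge1$. Homogeneity gives $b(z,G)=D$, and invariance gives $b(iz,G)=0$. So the component of $G$ orthogonal to $\C z$ has squared norm $D^2-b(G,G)\le D^2-1$. Hence $\operatorname{arccosh}D(\cdot,z')$ is $1$-Lipschitz for $d$, as required.

\emph{Step 2: segments.} Choose representatives with $b(z,z')=D(z,z')=\cosh\ell$, where $\ell>0$. For $0\le s\le\ell$, put
\[\gamma(s)=\frac{\sinh(\ell-s)\,z+\sinh(s)\,z'}{\sinh\ell},\]
meaning the corresponding multiple of a point of the geodesic $[z,z']$ in $\C\times K$. That geodesic lies in a flat sector, so $b(\gamma(s),\gamma(s))=1$. Also $\gamma$ stays in the ball.

Given $z''$, rotate it so that $D(\gamma(s),z'')=b(\gamma(s),z'')$. Its argument is then within $2/3$ of those of $z$ and $z'$. By convexity of $b(\cdot,z'')$,
\begin{equation}\label{comp}
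D(\gamma(s),z'')\le\frac{\sinh(\ell-s)\,D(z,z'')+\sinh(s)\,D(z',z'')}{\sinh\ell}.
\end{equation}
Apply this with $z''=z$, with $z''=z'$, and then with $z''=\gamma(s')$. We get
\[D(\gamma(s),\gamma(s'))\le\cosh(s-s').\]

\emph{Step 3: $\cosh d\le D$.} For the centre $z_0=(1,0)$ of the chart, the radial path gives $\cosh d(z_0,z)\le|a|=D(z_0,z)$. The same inequality holds for any $z_0$ and all $z$ close enough to it, because $b(z_0,z)$ can equally be computed in the chart centred at $z_0$. Indeed, near $z_0$ the space splits canonically into a flat Lorentzian factor, on which the local holonomy is trivial, and a transversal cone. In either chart, $2b(z_0,z)-2$ is the Lorentzian square of the displacement in the first factor plus the square of the distance in the second.

By Step~2, $d(\gamma(s),\gamma(s'))\le|s-s'|$ for $s'$ near $s$. Hence $d(z,z')\le\ell$.

So $\cosh d=D$, and $\gamma$ is a geodesic. Inequality~\eqref{comp} shows that geodesics are unique, and it is the $\CAT(-1)$ comparison between a vertex and a point of the opposite side.
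\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
Finitely many charts cover $\Pj(V)$. So $Y$ is complete and locally $\CAT(-1)$, and $Y/\PP=\Pj(V)$ is compact. As in Theorem~\ref{cones}, $Y$ is simply connected. By the Cartan--Hadamard theorem~\cite[II.4.1]{bh}, it is $\CAT(-1)$. The stabilizer in $\PP/\langle\bpi\rangle$ of a point over $[x]$ is the local fundamental group at $[x]$, which is a pure parabolic subgroup attached to $W_x$.
\end{proof}

\section{The curve graph}\label{s:graph}

From now on $n\ge3$. We first map a combinatorial model of $Y$ onto $\CC(W)$, and deduce hyperbolicity. We then study which geodesics of $Y$ make progress in $\CC(W)$.

\subsection{From $Y$ to $\CC(W)$}

For a twist $t$, let $\Sigma_t$ be its fixed set in $Y$. It is closed and convex, and non-empty by Theorem~\ref{space}. It contains no regular point, since $t\notin\langle\bpi\rangle$. If $t$ and $t'$ commute, then $t'$ preserves $\Sigma_t$, and it fixes the projection to $\Sigma_t$ of any point of $\Sigma_{t'}$. Thus
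\begin{equation}\label{meet}
\Sigma_t\cap\Sigma_{t'}\ne\varnothing\quad\text{for adjacent $t$ and $t'$.}
\end{equation}

Cover $\Pj(V)$ by finitely many small convex Fubini--Study balls $U_j$. We require that $U_j$ lies in the chart at its centre $[x_j]$, and meets only the hyperplanes through $x_j$. We also arrange that every proper irreducible $W_x$ occurs among the $W_{x_j}$.

Call the components of the preimages of the $U_j$ in $Y$ \emph{pieces}. They are uniformly bounded. There is $\eta>0$ such that every ball of radius $\eta$ in $Y$ lies in a piece. The stabilizer in $\PP$ of a piece $U$ over $U_j$ is $\langle\bpi\rangle\times\PP_U$, where $\PP_U=\BB_U\cap\PP$ for a parabolic subgroup $\BB_U$ attached to $W_{x_j}$.

Let $\NN$ be the intersection graph of the pieces. It is quasi-isometric to $Y$, hence hyperbolic. Each $U_j\cap U_k\cap\Pj(X)$ is connected, so $\NN$ has finitely many $\PP$-orbits of edges.

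For each $j$, choose one piece $U$ over $U_j$ and a twist $f(U)$ which commutes with its stabilizer. We take the twist of an irreducible factor of $\BB_U$, or any twist if $\BB_U$ is trivial. Extend $f$ equivariantly under $\PP$. The resulting map from the vertices of $\NN$ to those of $\CC(W)$ is surjective, and has two further properties:
\begin{itemize}
\item[$(F_1)$] every piece $U$ is at uniformly bounded distance from $\Sigma_{f(U)}$;
\item[$(F_2)$] if a twist $t$ stabilizes $U$, for instance if $\Sigma_t$ meets $U$, then $t$ is equal or adjacent to $f(U)$.
\end{itemize}

\begin{lemma}\label{conn}
The graph $\CC(W)$ is connected.
\end{lemma}

\begin{proof}
Fix $H\in\A$, and consider the balls $U_j$ which meet $\Pj(H)$. They are centred on $\Pj(H)$. Their union contains a generic projective line. By Zariski's theorem, its regular part carries the whole fundamental group of $\Pj(X)$. So the pieces over these balls span a connected subgraph $\NN_H$ of $\NN$.

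If two of these balls meet, they meet in $\Pj(H)$. So two adjacent vertices of $\NN_H$ are stabilized by a common meridian of $H$, and a meridian is a twist. By $(F_2)$, $f(\NN_H)$ lies in a single component of $\CC(W)$, which is $\PP$-invariant.

Any twist commutes with a meridian of some hyperplane $H'$. As $n\ge3$, the set $\Pj(H\cap H')$ is non-empty. So a $\PP$-conjugate of this meridian stabilizes a vertex of $\NN_H$. By $(F_2)$, the twist lies in the same component.
\end{proof}

\subsection{The graph $\CC(W)$ is hyperbolic}

We will use the following criterion.

\begin{theorem}[{\cite[Proposition~2.5]{kr}}]\label{kr}
Let $f$ be a Lipschitz surjection from the vertices of a connected hyperbolic graph to those of a connected graph. Suppose there is $M$ such that, whenever $f(U)$ and $f(U')$ are equal or adjacent, the image of every geodesic from $U$ to $U'$ has diameter at most $M$. Then the second graph is hyperbolic.
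\end{theorem}

\begin{proposition}\label{hyp}
The graph $\CC(W)$ is hyperbolic.
\end{proposition}

\begin{proof}
The map $f$ is Lipschitz, by Lemma~\ref{conn} and the finiteness of the set of orbits of edges. Suppose that $t=f(U)$ and $t'=f(U')$ are equal or adjacent. By~\eqref{meet}, $\Sigma_t\cup\Sigma_{t'}$ is a union of two intersecting convex sets, hence is uniformly quasiconvex in $Y$. By $(F_1)$ and the stability of quasi-geodesics, a geodesic of $\NN$ from $U$ to $U'$ stays uniformly close to pieces which meet $\Sigma_t\cup\Sigma_{t'}$. By $(F_2)$, its image has uniformly bounded diameter. Now apply Theorem~\ref{kr}.
\end{proof}

\subsection{How large is $\CC(W)$?}

Let $A$ be a geodesic line in $Y$. The nearest point projection of $\Sigma_t$ to $A$ is an interval $I_t$. By~\eqref{meet}, adjacent twists have intersecting intervals. Moreover, $\CAT(-1)$ comparison and the convexity of $\Sigma_t$ give:
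\begin{itemize}
\item[$(F_3)$] for every $\rho>0$ there is $R$ such that, if $I_t$ contains the segment of radius $R$ about $a\in A$, then $d(a,\Sigma_t)<\rho$.
\end{itemize}

\begin{lemma}\label{rec}
There are a line $A$ in $Y$, a number $\rho>0$, and points $a_k$ tending to infinity along $A$, each at distance at least $\rho$ from every $\Sigma_t$.
\end{lemma}

\begin{proof}
The developing map from the regular part of $Y$ to complex hyperbolic space extends continuously to $Y$. A singular point is fixed by a meridian, whose holonomy is a non-trivial complex reflection. So the singular points are sent into a countable union of complex hyperplanes. Almost every geodesic avoids this union, since each hyperplane has real codimension two. Hence almost every geodesic of $\Pj(X)$ is defined for all time.

By the charts and induction on the rank, $\Pj(X)$ has finite volume. By Poincar\'e recurrence, some complete geodesic returns to a compact subset of $\Pj(X)$ at arbitrarily large times. Take for $A$ one of its lifts.
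\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Connectivity and hyperbolicity are Lemma~\ref{conn} and Proposition~\ref{hyp}. Take $A$, $\rho$ and the $a_k$ from Lemma~\ref{rec}, and $R$ from $(F_3)$. We may assume that consecutive $a_k$ are more than $R$ apart. Then each $I_t$ contains at most two of them.

Let $t_k=f(U)$ for a piece $U$ containing $a_k$. By $(F_1)$, $I_{t_k}$ comes within a bounded distance of $a_k$. Along a path of length $m$ from $t_0$ to $t_k$, the intervals $I_t$ have connected union. This union contains at least $k-O(1)$ of our points, and at most $2(m+1)$. So the distance from $t_0$ to $t_k$ tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nt}]
Passing to a power, let $g\in\PP$. We show that $g$ commutes with a twist or is loxodromic on $\CC(W)$.

If $g$ moves some point of $Y$ by less than $\eta$, then it stabilizes a piece $U$, and commutes with $f(U)$. Otherwise $g$ has positive translation length. Since $Y$ is complete and $\CAT(-1)$, it has an axis $A$. If the intervals $I_t$ have bounded length, then the distance from $t$ to $g^mtg^{-m}$ grows linearly in $m$, and $g$ is loxodromic.

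Suppose finally that these lengths are unbounded. Fix $a\in A$, and a piece $U$ containing the ball of radius $\eta$ about $a$. Let $m\ge0$. By $(F_3)$, after conjugating by a power of $g$, we find a twist $t$ such that $\Sigma_t$ meets each of $U,gU,\dots,g^mU$. So for $0\le i\le m$ we can write $t=\bpi^kq$ with $q\in g^i\PP_Ug^{-i}$. The integer $k$ is the winding number of $t$ around a hyperplane missing the centre of the ball under $U$. It does not depend on $i$, so neither does $q$, and $q\ne1$. By~\eqref{inter},
\[\BB_m=\bigcap_{i=0}^mg^i\BB_Ug^{-i}\]
is a non-trivial proper parabolic subgroup.

Nested parabolic subgroups with the same image in $W$ are equal. So $\BB_m=\BB_{m+1}$ for some $m$. Then $\BB_m\subset g\BB_mg^{-1}$, and equality holds for the same reason. Let $t'$ be the twist of an irreducible factor of $\BB_m$. Both $t'$ and $gt'g^{-1}$ lie in $\BB_m\cap\PP$. They have the same image under the retraction, since the image of $t'$ is central. Hence they are equal.
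\end{proof}

\subsection{Conclusion}

For mapping class groups, the hyperbolicity of the curve graph is the first step towards a description of the whole group by subsurface projections. We have not constructed such projections here. The convex sets $\Sigma_t$ are natural candidates for their targets, which suggests:

\begin{question}
Is every complex braid group hierarchically hyperbolic, with $\CC(W)$ as its top-level space?
\end{question}

\end{document}
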